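\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{remark}[lemma]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\T}{\mathbb T}
\newcommand{\im}{\mathrm i}
\newcommand{\cX}{\mathcal X}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cS}{\mathcal S}
\newcommand{\cK}{\mathcal K}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cR}{\mathcal R}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\cH}{\mathcal H}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\be}{\mathbf e}

\title[Energy cascade of internal gravity waves]{Energy cascade and the zeroth law for internal gravity waves\\ in the two-dimensional Boussinesq system}
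\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study a two-dimensional, stably stratified Boussinesq fluid on a rectangular torus, with viscosity and diffusivity $\nu$ and buoyancy frequency $N$, driven by a single standing plane wave. For a dense set of aspect ratios, for every small $\nu$ and every $N\ge\nu^{-\mathfrak p}$, we construct solutions, defined for all times, whose energy and dissipation rate are bounded above and below independently of $\nu$ and $N$. These flows obey the zeroth law of turbulence, although the density never overturns. They are bounded in $C^h$, where $h$ can be taken arbitrarily close to Onsager's exponent $1/3$, and their energy spectrum follows the corresponding power law down to the dissipation scale.

The energy travels along a self-similar succession of parametric subharmonic instabilities and wave mergers. The proof combines a classification of all resonant triads on these tori, the construction of equilibria with constant energy flux for the resonant system, and a quantitative normal hyperbolicity estimate.
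\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A linearly stratified, incompressible fluid with Brunt--V\"ais\"al\"a frequency $N$ is described in the Boussinesq approximation by a velocity $u=(u_1,u_2)$ and a buoyancy $b=N\theta$. With equal viscosity and diffusivity $\nu>0$, and with a body force $F$, the equations are
\begin{equation}\label{bouss}
\begin{aligned}
\partial_t\theta+u\cdot\nabla\theta-Nu_2&=\nu\Delta\theta,\\
\partial_tu+u\cdot\nabla u+\nabla P+N\theta\,(0,1)&=\nu\Delta u+F,\qquad \nabla\cdot u=0 .
\end{aligned}
\end{equation}
We pose them on the torus $\T_L=(\R/2\pi\Z)\times(\R/2\pi L^{-1}\Z)$, whose dual lattice is $\Lambda=\Z\times L\Z$, and we write $U=(u,\theta)$. Linear waves with wavevector $k$ oscillate at the frequency $N\omega_k$, where $\omega_k=k_1/|k|$. The energy balance is
\[
\tfrac12\tfrac{d}{dt}\|U\|_{L^2}^2+\nu\|\nabla U\|_{L^2}^2=(F,u)_{L^2}.
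\]

\subsection*{State of the art on the Boussinesq equations}
For the inviscid system, small localized solutions are known to exist for long times \cite{JW}, small scales can form \cite{KPY}, and smooth forces can produce singularities \cite{AB}.

Concerning internal waves, Bianchini, Maspero and Pasquali \cite{BMP} proved that small inviscid plane waves are spectrally unstable through resonant triads. This is the Triadic Resonant Instability, called Parametric Subharmonic Instability (PSI) when the two secondary waves are short and have half the primary frequency. Bianchini, Franzoi and Maspero \cite{BFM} then proved nonlinear instability for the forced viscous system, with viscosity comparable to the wave amplitude. Both results describe the onset of one transfer of energy.

\subsection*{Internal waves and the scope of this work}
The physical interest of these instabilities lies in what follows their onset. Repeated resonances are thought to carry the energy of a large-scale wave to the scales where it is dissipated and the fluid is mixed \cite{DJOV,Bro}. The mathematical form of this expectation is the \emph{zeroth law of turbulence}: under a fixed large-scale force, the dissipation rate stays comparable to the cube of the typical velocity as $\nu\to0$.

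The zeroth law holds for the dyadic model \cite{CF}. For the three-dimensional Navier--Stokes equations, examples of non-vanishing dissipation were given in \cite{BDL,JS,CP}, and Cheskidov \cite{Ch} obtained it for long-time averages, saturating the upper bound of \cite{DF}. In these works the force depends on $\nu$, is controlled uniformly only in norms of low regularity, and drives the small scales directly. We know of no earlier proof of a sustained cascade of internal waves.

Here the force is the simplest model of a wave maker,
\begin{equation}\label{force}
F(t,x)=\cos(N\omega_{k_*}t)\,\sin(k_*\cdot x)\,\frac{k_*^\perp}{|k_*|},
\end{equation}
so that all the small scales must be produced by the nonlinearity.

\begin{theorem}\label{main}
Let $0<\alpha<1/3$. There are $h\in(\alpha,1/3)$ and a dense set of values of $L>0$, for each of which there exist $k_*\in\Lambda$ and constants $c,C,\mathfrak p,\nu_0>0$ with the following property. For every $0<\nu\le\nu_0$ and every $N\ge\nu^{-\mathfrak p}$, system \eqref{bouss}--\eqref{force} has a smooth solution on $\R\times\T_L$ such that, for all $t\in\R$:
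\begin{enumerate}
\item[(i)] \emph{(Bounded amplitude)} $\|U(t)\|_{L^2}\ge c$ and $\|U(t)\|_{C^h}\le C$.
\item[(ii)] \emph{(Zeroth law)} $c\le\nu\|\nabla U(t)\|_{L^2}^2\le C$. Moreover
\[
\nu\int_t^{t+1}\|\nabla u\|_{L^2}^2\ge c,\qquad \nu\int_t^{t+1}\|\nabla\theta\|_{L^2}^2\ge c .
\]
\item[(iii)] \emph{(Inertial range)} For $1\le K\le c\,\nu^{-1/(2-2h)}$,
\[
cK^{-2h}\le\sum_{|k|\ge K}|\widehat U(t,k)|^2\le CK^{-2h}.
\]
\item[(iv)] \emph{(No overturning)} $\|\nabla u(t)\|_{L^\infty}\le\nu N$ and $\|\nabla b(t)\|_{L^\infty}\le\nu N^2$.
\end{enumerate}
\end{theorem}

As $h\to1/3$, the exponents in (iii) tend to those of Kolmogorov's spectrum $K^{-5/3}$ and of his dissipation wavenumber $\nu^{-3/4}$. By (i), the modes $|k|\le K$ dissipate at most $C\nu K^{2-2h}$. The mean energy flux is therefore asymptotically constant in the inertial range.

The theorem can be restated for small waves at $N=1$, as in \cite{BMP,BFM}. With $\epsilon=1/N$, the field $\epsilon U(\epsilon t)$ solves \eqref{bouss} with $N=1$, viscosity $\epsilon\nu$ and a force of size $\epsilon^2$. Hence, for viscosity $\epsilon^{1+\gamma}$ with $0<\gamma\le1/\mathfrak p$, a wave field of amplitude $\epsilon$ dissipates energy forever at the rate $\epsilon^3$.

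\begin{remark}
The exponent $1/3$ cannot be exceeded, whatever $N$ is. This follows from the argument of \cite{CET,DE}. Suppose that $U$ is bounded in $L^\infty_tC^\beta$ with $\beta\in(1/3,1)$. Mollify at scale $\ell$ with a kernel that leaves $F$ unchanged. The terms containing $N$ cancel in the energy balance of the mollified field, and the commutator estimate bounds the long-time mean of $(F,u)$ by $C(\ell^{3\beta-1}+\nu\ell^{2\beta-2})$. Taking $\ell=\nu^{1/(1+\beta)}$, the mean dissipation is $O(\nu^{(3\beta-1)/(1+\beta)})$.
\end{remark}

Theorem \ref{main} has definite limits. The stratification grows as $\nu\to0$, and the case of fixed $N$ and fixed force is not treated. The tori are special, and the spectrum is essentially lacunary. Finally, the solutions stay near linearly unstable equilibria of the resonant system, so we make no claim about typical initial data.

We now describe the proof. For large $N$ the dynamics is governed by resonant interactions \cite{Sch,EM}. We choose the torus so that every resonant triad of non-vertical wavevectors has the same three frequencies. A wave $C_j$ can then decay into two different pairs of subharmonics. These four waves can exchange partners and merge into a wave $C_{j+1}$, which has the frequency of $C_j$ and is $\rho$ times shorter, with $\rho$ an integer. The process repeats indefinitely, and the resonant system contains an exact shell model. We construct equilibria of this model with constant flux. For large $\rho$ they behave like a chain of masses and springs which is damped at its light end. Every oscillation of the chain is visible at that end, and this gives normal hyperbolicity with constants polynomial in $\nu^{-1}$. The equilibria then persist for all times in \eqref{bouss}.

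Several ingredients have precedents. Babin, Mahalov and Nicolaenko \cite{BMN} studied resonances of rotating fluids through the irreducibility of a quartic polynomial in the aspect ratio; see also \cite{GMN} for coupled resonant triads. Resonant sets organized in generations, in which pairs exchange partners, go back to \cite{CKSTT}. Chains of triads with constant flux were studied numerically in \cite{LPPR}. The last step is the Lyapunov--Perron method \cite{H}.

\subsection*{Notation and conventions}
We put $k^\perp=(-k_2,k_1)$ and $p\times q=p^\perp\cdot q$. The parameters are fixed in this order: $\rho$ and the torus, then a small constant $E_*$, then $\nu_0$. The symbols $\lesssim$, $\approx$ and $O(\varepsilon)$ involve \emph{absolute} constants. The constants $c,C$, and those in $\asymp$, may depend on $\rho$, the torus and $E_*$, but not on $\nu$, $N$ or the shell index. The symbol $o(1)$ refers to $\nu\to0$, uniformly in the shell index, unless another limit is indicated.

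\subsection*{Structure of the paper}
Section \ref{sec:res} derives the resonant system and the shell model inside it. Section \ref{sec:eq} constructs the equilibria and states the linear estimate, Proposition \ref{lin}. Section \ref{sec:pert} deduces Theorem \ref{main}, and Section \ref{sec:lin} proves Proposition \ref{lin}. Section \ref{sec:phys} relates the construction to the physical literature. The arithmetic Lemma \ref{arith} is proved in Appendix \ref{app}.

\section{Internal standing waves and the resonant system}\label{sec:res}

\subsection{The resonant system}
We work with fields that are odd in $x$, a class preserved by \eqref{bouss}--\eqref{force}. Let $\Lambda_+$ consist of the $k\in\Lambda$ with $k_1>0$, or with $k_1=0$ and $k_2>0$. Then
\[
U=\sum_{k\in\Lambda_+}(u_k\be_k,\theta_k)\sin(k\cdot x),\qquad \be_k=k^\perp/|k|,\qquad u_k,\theta_k\in\R .
\]
Put $z_k=u_k+\im\theta_k$ and $z_{-k}=\overline{z_k}$, and write $z^+=z$, $z^-=\bar z$. We identify $U$ with the sequence $(z_k)$. The real Hilbert space $\cX^s$ has the norm $\|z\|_s^2=\sum_{\Lambda_+}|k|^{2s}|z_k|^2$, equivalent to the $H^s$ norm.

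The transport term contributes $-\frac12\sum_{p+q=k}\frac{p\times q}{|p|}u_p\big((\be_q\cdot\be_k)u_q+\im\theta_q\big)$ to $\dot z_k$. Symmetrizing in $p$ and $q$, we obtain the classical form of the equations (cf.\ \cite{Ripa}):
\begin{equation}\label{zeq}
\begin{aligned}
\dot z_k={}&(\im N\omega_k-\nu|k|^2)z_k+\delta_{k,k_*}\cos(N\omega_{k_*}t)\\
&+\frac1{16}\sum_{p+q=k}\ \sum_{\sigma,\sigma'=\pm}\frac{p\times q}{|p||q||k|}\,(\sigma|p|-\sigma'|q|)(\sigma|p|+\sigma'|q|+|k|)\,z_p^\sigma z_q^{\sigma'} .
\end{aligned}
\end{equation}
We will have $\omega_{k_*}>0$. Set $z_k=e^{\im N\omega_kt}V_k$, which preserves all the norms $\|\cdot\|_s$. A quadratic term is \emph{resonant} if $\omega_k=\sigma\omega_p+\sigma'\omega_q$. Equation \eqref{zeq} becomes
\begin{equation}\label{Veq}
\dot V=\cF(V)+\cE(Nt,V),\qquad \cF(V)=\nu\Delta V+\overline\cB(V,V)+\tfrac12\delta_{\cdot,k_*}.
\end{equation}
Here $\overline\cB$ is the sum of the resonant terms, and
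\[
\cE(\tau,V)=\cB(\tau;V,V)-\overline\cB(V,V)+\tfrac12e^{-2\im\omega_{k_*}\tau}\delta_{\cdot,k_*},
\]
where $\cB(\tau;\cdot,\cdot)$ is the transport term conjugated by the linear wave group. Since $H^{3/2}$ is an algebra and $\overline\cB$ is the time average of $\cB$,
\begin{equation}\label{bil}
\|\cB(\tau;V,W)\|_{3/2}+\|\overline\cB(V,W)\|_{3/2}\le C\|V\|_{5/2}\|W\|_{5/2}.
\end{equation}
We call $\dot V=\cF(V)$ the \emph{resonant system}.

\subsection{The resonant triads}
Let $\rho>2$ be an integer with $\rho\equiv2\pmod{55}$. For a rational number $s_b>2$ define
\[
s_a=\frac{\rho+1}{\rho-1}\,s_b,\qquad \eta=\frac{s_b+1}{s_b-1},\qquad \xi=\frac{s_a+1}{s_a-1},
\]
so that $\rho=(s_a+s_b)/(s_a-s_b)$. Let $r>0$ be the solution of
\begin{equation}\label{reso}
\omega_a+\omega_b=\omega_c,\qquad \omega_a=\frac1{\sqrt{1+rs_a^2}},\quad\omega_b=\frac1{\sqrt{1+rs_b^2}},\quad\omega_c=\frac1{\sqrt{1+r}} .
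\end{equation}
It exists and is unique, because $(\omega_a+\omega_b)/\omega_c$ decreases strictly in $r$ from $2$ to $s_a^{-1}+s_b^{-1}<1$.

\begin{lemma}\label{arith}
For each such $\rho$ there is a dense set of rational $s_b>2$ for which:
\begin{enumerate}
\item[(i)] The number $r$ is algebraic of degree $4$. If $s_1,s_2,s_3\in\Q$ and $\sum_i\pm(1+rs_i^2)^{-1/2}=0$ for some choice of signs, then $\{|s_1|,|s_2|,|s_3|\}=\{1,s_b,s_a\}$.
\item[(ii)] The numbers $\rho,\eta,\xi$ are multiplicatively independent.
\end{enumerate}
\end{lemma}

See Appendix \ref{app} for the proof. We fix such an $s_b$ and take any $L$ in the dense set $\sqrt r\,\Q_+$. For $m\in\Q_+$ and $\varsigma=\pm$, let
\[
\begin{gathered}
A(m,\varsigma)=m(s_b-1)(1,\varsigma s_a\sqrt r),\qquad B(m,\varsigma)=m(s_a-1)(1,\varsigma s_b\sqrt r),\\
C(m,\varsigma)=m(s_a-s_b)(1,\varsigma\sqrt r).
\end{gathered}
\]
These vectors have frequencies $\omega_a,\omega_b,\omega_c$, respectively. Comparing components, one checks that
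\begin{equation}\label{triads}
\begin{aligned}
C(m,\varsigma)&=B(m,\varsigma)-A(m,\varsigma)=B(\xi m,-\varsigma)-A(\eta m,-\varsigma),\\
C(\rho m,-\varsigma)&=A(m,\varsigma)+B(\xi m,-\varsigma)=A(\eta m,-\varsigma)+B(m,\varsigma).
\end{aligned}
\end{equation}
We call \emph{triads} the triples $(C,A,B)$ of lattice vectors that appear in these relations.

\begin{lemma}\label{terms}
The equations with $k_1=0$ contain no nonzero resonant term. The other equations contain only the following two kinds.
\begin{enumerate}
\item[(a)] For each triad $(C,A,B)$, the terms
\begin{equation}\label{3w}
\dot V_C=\Gamma V_AV_B+\dots,\quad \dot V_A=-\frac{\omega_a}{\omega_c}\Gamma V_C\overline{V_B}+\dots,\quad \dot V_B=-\frac{\omega_b}{\omega_c}\Gamma V_C\overline{V_A}+\dots
\end{equation}
Here $\Gamma$ is real and, in terms of the polar angles $\vartheta_A,\vartheta_B,\vartheta_C\in(-\frac\pi2,\frac\pi2)$,
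\begin{equation}\label{Gamma}
|\Gamma|=\frac{|C|}2\,\Big|\sin\Big(\frac{\vartheta_A+\vartheta_B}2-\vartheta_C\Big)\Big|\cos\frac{\vartheta_A-\vartheta_C}2\,\cos\frac{\vartheta_B-\vartheta_C}2 .
\end{equation}
\item[(b)] In the equation for $k$, multiples of $V_p^\pm V_{k'}$, where $k'=(k_1,-k_2)$ and $p=k-k'$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $k_1=0$. If $p_1=-q_1\ne0$, resonance forces $\sigma|p|=\sigma'|q|$. If $p_1=q_1=0$, then $p\times q=0$. In both cases the coefficient in \eqref{zeq} vanishes. If $k_1>0$ and $p_1=0$, resonance forces $\sigma'=+$ and $|q|=|k|$, which is case (b).

Suppose that $k_1,p_1,q_1$ are all nonzero. The three slopes belong to $\sqrt r\,\Q$. By Lemma \ref{arith}(i), the vectors are, up to sign, of the types $A$, $B$, $C$, and the resonance is \eqref{reso}. A vector has a unique decomposition along two independent directions. Hence each $C$ has exactly four decompositions $C=\pm A\pm B$, and \eqref{triads} lists them all.

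Write $C=\iota_AA+\iota_BB$ with $\iota_A,\iota_B=\pm1$. Put $\ell_A=\iota_A|A|$, $\ell_B=\iota_B|B|$ and $\ell_C=|C|$. By \eqref{zeq},
\begin{equation}\label{Gamma0}
\Gamma=\frac{\iota_A\iota_B\,A\times B}{8|A||B||C|}\,(\ell_A-\ell_B)(\ell_A+\ell_B+\ell_C).
\end{equation}
The coefficients in the other two equations are $-\Gamma\frac{\ell_C-\ell_B}{\ell_A-\ell_B}$ and $-\Gamma\frac{\ell_A-\ell_C}{\ell_A-\ell_B}$. The horizontal component of the vector relation is $\omega_c\ell_C=\omega_a\ell_A+\omega_b\ell_B$. Together with \eqref{reso}, it gives \eqref{3w}.

Finally, put $y_1=\vartheta_B-\vartheta_C$ and $y_2=\vartheta_C-\vartheta_A$. The law of sines gives
\[
\ell_A:\ell_B:\ell_C=\sin y_1:\sin y_2:\sin(y_1+y_2).
\]
Insert this in \eqref{Gamma0}, and use the identities $\sin y_1-\sin y_2=2\cos\frac{y_1+y_2}2\sin\frac{y_1-y_2}2$ and $\sin y_1+\sin y_2+\sin(y_1+y_2)=4\sin\frac{y_1+y_2}2\cos\frac{y_1}2\cos\frac{y_2}2$. The result is \eqref{Gamma}.
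\end{proof}

\subsection{The invariant shell model}
For $j\in\Z$, with $m=m_0\rho^j$ and $\varsigma=(-1)^j$, define
\[
C_j=C(m,\varsigma),\quad A_j=A(m,\varsigma),\quad B_j=B(m,\varsigma),\quad A_j'=A(\eta m,-\varsigma),\quad B_j'=B(\xi m,-\varsigma).
\]
We choose the integer $m_0\ge1$ so that these vectors lie in $\Lambda$ for $j=0$, and hence for all $j\ge0$. We set $k_*=C_0$. Let $\cS$ be the set of all these vectors that lie in $\Lambda$. We call $\{A_j,A_j',B_j,B_j'\}$ the $j$-th \emph{gate}. Its triads are
\begin{equation}\label{gate}
(C_j,A_j,B_j),\quad(C_j,A_j',B_j'),\quad(C_{j+1},A_j,B_j'),\quad(C_{j+1},A_j',B_j).
\end{equation}

\begin{lemma}\label{closed}
A triad is one of \eqref{gate} if its vector $C$ lies in $\cS$, or if both its vectors $A$ and $B$ do. The mirror image $(k_1,-k_2)$ of a vector of $\cS$ is not in $\cS$. In particular, the sequences supported in $\cS$ form an invariant subspace of the resonant system.
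\end{lemma}

\begin{proof}
Consider a triad \eqref{triads} with parameters $(m,\varsigma)$. If $C\in\cS$, then $(m,\varsigma)=(m_0\rho^j,(-1)^j)$ for some $j$. If $A,B\in\cS$, then $m/m_0$ belongs to $\rho^\Z\eta^\Z\cap\rho^\Z\xi^\Z$, which is $\rho^\Z$ by Lemma \ref{arith}(ii). The sign $\varsigma$ is then determined by $A$. By the same independence, the length and type of a vector of $\cS$ determine the sign of its slope. Invariance now follows from Lemma \ref{terms}.
\end{proof}

In the variables $V_k/\sqrt{\omega_k}$, the three coefficients in \eqref{3w} have the same modulus $|\Gamma|\sqrt{\omega_a\omega_b/\omega_c}$. We multiply these variables by a common positive constant, so that this modulus equals $1$ for the triad $(C_0,A_0,B_0)$.

Next we rotate their phases, inductively in $j\ge0$. The phases at $B_j,A_j',B_j',C_{j+1}$ enter the arguments of the four couplings \eqref{gate} through a matrix of determinant $\pm2$, so these arguments can be prescribed. Call the resulting amplitudes $c_j\in\mathbb C$ at $C_j$, $a_j\in\mathbb C^2$ at $(A_j,A_j')$, and $b_j\in\mathbb C^2$ at $(B_j,B_j')$. With $\mu=\nu|C_0|^2$, and with the amplitudes of negative index equal to zero, the resonant system on $\cS$ is
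\begin{equation}\label{shell}
\begin{aligned}
\dot a_j&=\rho^jM(c_j,c_{j+1})\,\overline{b_j}-\mu\rho^{2j+2}D_aa_j,\\
\dot b_j&=\rho^jM(c_j,c_{j+1})^T\,\overline{a_j}-\mu\rho^{2j+2}D_bb_j,\\
\dot c_j&=-\rho^ja_j^TM(1,0)b_j-\rho^{j-1}a_{j-1}^TM(0,1)b_{j-1}-\mu\rho^{2j}c_j+f\delta_{j0}.
\end{aligned}
\end{equation}
Here $f>0$ is independent of $\nu$, and
\[
M(c,c')=\begin{pmatrix}c&-\gamma_3c'\\-\gamma_4c'&\gamma_2c\end{pmatrix},\quad
D_a=\frac{\operatorname{diag}(|A_0|^2,|A_0'|^2)}{|C_1|^2},\quad D_b=\frac{\operatorname{diag}(|B_0|^2,|B_0'|^2)}{|C_1|^2}.
\]
The numbers $\gamma_2,\gamma_3,\gamma_4$ are the values of $|\Gamma|$ for the last three triads in \eqref{gate}, divided by its value for the first. They do not depend on $j$ or $m_0$. The next lemma shows that they are positive for our parameters. We put
\[
\kappa=\sqrt{\gamma_2/(\gamma_3\gamma_4)},\qquad\text{so that}\qquad\det M(1,\kappa)=0 .
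\]

\begin{lemma}\label{asym}
Given $\varepsilon>0$, one can choose $\rho$ and $s_b$ so that $\kappa=\rho^{-h}\le\varepsilon$ with $h\in(\alpha,1/3)$, and so that $\gamma_2$, $\kappa\gamma_3$, $\kappa\gamma_4$ and the diagonal entries of $D_a,D_b$ all lie in $[1-\varepsilon,1+\varepsilon]$.
\end{lemma}

\begin{proof}
Fix $h_0\in(\alpha,1/3)$. Choose $s_b$ as in Lemma \ref{arith} with $|s_b-2\rho^{1-h_0}|\le1$, and let $\rho\to\infty$. Since $2\omega_a\le\omega_c\le2\omega_b$, we have
\[
3/(s_a^2-4)\le r\le3/(s_b^2-4).
\]
Hence $|\vartheta_A|,|\vartheta_B|\to\pi/3$ and $|\vartheta_C|\sim\frac{\sqrt3}2\rho^{h_0-1}$. Moreover $|\vartheta_A|-|\vartheta_B|$ is of order $1/\rho$, which is negligible compared with $|\vartheta_C|$.

In the first two triads of \eqref{gate}, the angles $\vartheta_A,\vartheta_B$ have the same sign, and \eqref{Gamma} gives $|\Gamma|\sim\frac38\cdot\frac{\sqrt3}2|C_j|$. In the last two they have opposite signs, and $|\Gamma|\sim\frac38|\vartheta_C|\,\rho|C_j|$. Thus $\gamma_2\to1$, while $\gamma_3\sim\gamma_4\sim\rho^{h_0}$ and $\kappa\sim\rho^{-h_0}$. Finally, the lengths of $A_0,A_0',B_0,B_0',C_1$ are all asymptotic to $2m_0s_b$.
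\end{proof}

From now on $\varepsilon$ is a small absolute constant and $\rho,s_b$ are as in Lemma \ref{asym}. In particular $\rho\kappa^3>1$ and $\rho\kappa>\kappa^{-2}\ge\varepsilon^{-2}$.

\section{Equilibria with constant energy flux}\label{sec:eq}

Let $E_*>0$ be a small constant, to be fixed in Section \ref{sec:lin}. Define the number $n=n(\nu)$ of active gates by
\begin{equation}\label{ndef}
E:=\mu(\rho\kappa)^{2n}\in\big((\rho\kappa)^{-2}E_*,E_*\big].
\end{equation}
Then
\begin{equation}\label{nsize}
\rho^n\asymp\nu^{-1/(2-2h)},\qquad \mu(\rho/\kappa)^n=E(\rho\kappa^3)^{-n}=o(1).
\end{equation}

\begin{proposition}\label{equil}
For small $\nu$, system \eqref{shell} has a real equilibrium $Z$ whose only nonzero components are $c_0,\dots,c_n$ and $w_j=(a_j,b_j)\in\R^4$ for $0\le j<n$. For some $\zeta\approx f/E$,
\begin{equation}\label{sizes}
c_j=\kappa^j\zeta\,(1+o(1)),\qquad |w_j|^2\approx f(\rho\kappa)^{-j}.
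\end{equation}
\end{proposition}

\begin{proof}
For $c,c'>0$ let $\mathsf m(c,c')=D_a^{-1/2}M(c,c')D_b^{-1/2}$. The matrices $\mathsf m\mathsf m^T$ and $\mathsf m^T\mathsf m$ have negative off-diagonal entries. Their smaller eigenvalue is therefore simple, with unit eigenvectors $\hat a$ and $\hat b$ having positive entries. Thus
\[
\mathsf m\hat b=\Phi\hat a,\qquad \mathsf m^T\hat a=\Phi\hat b,\qquad \Phi(c,c')=\det\mathsf m/\|\mathsf m\| .
\]
The function $\Phi$ is smooth and homogeneous of degree one, and $\Phi(1,\kappa)=0$. Its derivatives are
\[
\partial_1\Phi=\hat a^T\mathsf m(1,0)\hat b>0,\qquad \partial_2\Phi=\hat a^T\mathsf m(0,1)\hat b<0 .
\]
At $(1,\kappa)$, Lemma \ref{asym} gives $\hat a,\hat b=(1,1)/\sqrt2+O(\varepsilon)$ and $\partial_1\Phi=1+O(\varepsilon)$.

Write $\Phi_j,\hat a_j,\hat b_j$ for the values at $(c_j,c_{j+1})$. We look for
\[
a_j=\sqrt{I_j}\,D_a^{-1/2}\hat a_j,\qquad b_j=\sqrt{I_j}\,D_b^{-1/2}\hat b_j,\qquad I_j>0 .
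\]
With $I_{-1}=I_n=0$, the stationary equations become
\begin{align}
\Phi(c_j,c_{j+1})&=\mu\rho^{j+2},&&0\le j<n,\label{E1}\\
\rho^jI_j\partial_1\Phi_j+\rho^{j-1}I_{j-1}\partial_2\Phi_{j-1}+\mu\rho^{2j}c_j&=f\delta_{j0},&&0\le j\le n.\label{E2}
\end{align}

Put $c_n=\kappa^n\zeta$ with $\zeta\in[f/(4E),2f/E]$, and solve \eqref{E1} downwards. Since $\Phi$ increases to $+\infty$ in its first argument, this gives $c_j=c_{j+1}\psi(\mu\rho^{j+2}/c_{j+1})$. The function $\psi$ is smooth on $[0,\infty)$, with $\psi\ge\psi(0)=1/\kappa$. Hence $c_j\ge\kappa^j\zeta$. By \eqref{nsize}, the sum over $j$ of the arguments of $\psi$ is $o(1)$. Multiplying the recursion, and its derivative in $\zeta$, over $j$, we find
\begin{equation}\label{dj}
c_j=\kappa^j\zeta(1+o(1)),\qquad d_j:=\partial_\zeta c_j=\kappa^j(1+o(1)).
\end{equation}
Differentiating \eqref{E1} gives
\begin{equation}\label{tangent}
\partial_1\Phi_j\,d_j+\partial_2\Phi_j\,d_{j+1}=0 .
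\end{equation}

Now multiply \eqref{E2} by $d_j$ and set $\Pi_j=\rho^jI_j\partial_1\Phi_jd_j$. By \eqref{tangent}, the equations read $\Pi_j-\Pi_{j-1}+\mu\rho^{2j}c_jd_j=fd_0\delta_{j0}$, with $\Pi_{-1}=\Pi_n=0$. They are equivalent to
\[
\Pi_j=\sum_{i=j+1}^n\mu\rho^{2i}c_id_i\quad(0\le j<n),\qquad\sum_{i=0}^n\mu\rho^{2i}c_id_i=fd_0 .
\]
Each of these sums lies between $\frac34E\zeta$ and $2E\zeta$. The last equation therefore has a solution $\zeta\in[f/(4E),2f/E]$, by the intermediate value theorem. The other equations define $I_j>0$, with $\Pi_j\approx f$. This proves \eqref{sizes}.
\end{proof}

By Lemma \ref{closed}, $Z$ defines a zero of $\cF$, which we also denote by $Z$. It belongs to a torus of zeros. For $\varphi\in\R^n$, define $R_\varphi=\exp(\sum_l\varphi_l\cJ_l)$ as follows. When $m/m_0\in\rho^l\eta^\Z\xi^\Z$ with $0\le l<n$, it multiplies the amplitude at $A(m,\pm)$ by $e^{\im\varphi_l}$ and that at $B(m,\pm)$ by $e^{-\im\varphi_l}$. It fixes all other amplitudes.

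This is well defined by Lemma \ref{arith}(ii), and it is an isometry of each $\cX^s$. The vectors $A$ and $B$ of a triad belong to the same class, and so do mirror images. Hence Lemma \ref{terms} gives
\begin{equation}\label{equiv}
\cF(R_\varphi V)=R_\varphi\cF(V).
\end{equation}

The main estimate says that the torus $\{R_\varphi Z\}$ is normally hyperbolic, with polynomial constants. We use the maximum norm on $\R^n$.

\begin{proposition}\label{lin}
Let $\varepsilon$, $E_*$ and $\nu$ be small enough, and let $\cL=D\cF(Z)$. There is a number $\cK=\nu^{-C}$, with $C\ge1$ and $\|Z\|_3\le\cK$, such that:
\begin{enumerate}
\item[(i)] There is a projection $\mathsf P_0Y=\sum_l\pi_l(Y)\cJ_lZ$ onto the span of the vectors $\cJ_lZ$, with $\mathsf P_0\cL=\cL\mathsf P_0=0$ and $|\pi(Y)|\le\cK\|Y\|_{3/2}$.
\item[(ii)] On $\ker\mathsf P_0$, the operator $\partial_t-\cL$ has a Green function $\cG(t)$, $t\ne0$, with
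\[
\|\cG(t)\|_{\cX^{3/2}\to\cX^3}\le\cK(1+|t|^{-3/4})e^{-2|t|/\cK}.
\]
\end{enumerate}
\end{proposition}

We first show how Proposition \ref{lin} implies the theorem, and we prove it in Section \ref{sec:lin}.

\section{Perturbative approach to the torus of equilibria}\label{sec:pert}

\begin{lemma}\label{avg}
Let $0<\delta<1$ and $N\ge(\cK/\delta)^C$, with $C$ large and $\nu$ small. There is a map $V=Y+N^{-1}\Psi(Nt,Y)$, defined for $\|Y\|_3\le2\cK$ and satisfying $\|V-Y\|_3\le\delta$, which sends solutions of
\begin{equation}\label{Yeq}
\dot Y=\cF(Y)+\cR(t,Y)
\end{equation}
to solutions of \eqref{Veq}. The remainder $\cR$ takes values in $\cX^{3/2}$, is continuous in $t$, and has $C^1$ norm at most $\delta$ on this ball, uniformly in $t$.
\end{lemma}

\begin{proof}
Let $P_K$ be the projection onto the modes $|k|\le K$. The function $\cE(\tau,P_KY)$ is a sum of at most $CK^4$ monomials in $P_KY$. Each is multiplied by $e^{\im\Omega\tau}$, where $\Omega=-2\omega_{k_*}$ or $\Omega=\pm\omega_k\pm\omega_p\pm\omega_q\ne0$, with $|k|,|p|,|q|\le2K$.

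The number $L^2$ is algebraic of degree $4$. So a fixed integer multiple of $|k||p||q|\Omega$ is a nonzero algebraic integer of degree at most $32$, whose conjugates are bounded by $CK^3$. Its norm has modulus at least $1$, and therefore $|\Omega|\ge cK^{-96}$.

Integrating term by term in $\tau$, we obtain $\Psi$ with $\partial_\tau\Psi(\tau,Y)=\cE(\tau,P_KY)$. It depends only on $P_KY$, takes values in the range of $P_{2K}$, and has $C^2$ norm at most $(K\cK)^C$ on the ball, uniformly in $\tau$. Then $V$ solves \eqref{Veq} provided that
\[
\dot Y=(I+N^{-1}D_Y\Psi)^{-1}\big[\cF(V)+\cE(Nt,V)-\cE(Nt,P_KY)\big].
\]
We have $D_Y\Psi=D_Y\Psi\,P_K$, and $V-Y$ has only frequencies $|k|\le 2K$. So the right-hand side equals
\[
\cF(Y)+\big[\cE(Nt,Y)-\cE(Nt,P_KY)\big]
\]
up to a term of $C^1$ norm at most $(K\cK)^C/N$. By \eqref{bil} and the bound $\|Y-P_KY\|_{5/2}\le K^{-1/2}\|Y\|_3$, the bracket has $C^1$ norm at most $C\cK^2K^{-1/2}$. Choose $K=(2C\cK^2/\delta)^2$, and then take $N$ large.
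\end{proof}

\begin{lemma}\label{persist}
There is $\mathfrak p$ such that, for small $\nu$ and $N\ge\nu^{-\mathfrak p}$, equation \eqref{Veq} has a solution $V\in C(\R;\cX^3)$ with
\begin{equation}\label{close}
\|V(t)-R_{\varphi(t)}Z\|_3\le\nu\qquad\text{for all }t\in\R,
\end{equation}
for some function $\varphi:\R\to\R^n$.
\end{lemma}

\begin{proof}
Let $\varrho=\cK^{-5}$, and apply Lemma \ref{avg} with $\delta=\varrho^2$. We look for $Y=R_\varphi(Z+W)$, with $\mathsf P_0W=0$ and $\|W\|_3\le\varrho$. By \eqref{equiv}, equation \eqref{Yeq} becomes
\[
\dot W+\sum_l\dot\varphi_l\cJ_l(Z+W)=\cL W+\cN,\qquad \cN=\overline\cB(W,W)+R_{-\varphi}\cR\big(t,R_\varphi(Z+W)\big).
\]
In $\cX^{3/2}$, the term $\cN$ has size at most $C\varrho^2$, and its Lipschitz constant in $(\varphi,W)$ is at most $C\varrho$.

Applying $\pi$ gives $\dot\varphi+\pi(\sum_l\dot\varphi_l\cJ_lW)=\pi(\cN)$. Since $\cK\varrho\ll1$, this can be solved for $\dot\varphi$. We arrive at the equivalent system
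\[
\dot\varphi=\Theta(t,\varphi,W),\qquad \dot W=\cL W+\cH(t,\varphi,W),\qquad \cH=(I-\mathsf P_0)\Big(\cN-\sum_l\Theta_l\cJ_lW\Big).
\]
Both $\Theta$ and $\cH$ have size at most $C\cK^2\varrho^2$ and Lipschitz constant at most $C\cK^2\varrho$.

Consider the continuous pairs $(\varphi,W)$ on $\R$ with $\mathsf P_0W=0$, $\sup_t\|W\|_3\le\varrho$ and $|\varphi(t)|\le|t|$. They form a complete metric space for the distance
\[
\sup_te^{-|t|/\cK}\big(|\varphi-\tilde\varphi|+\|W-\tilde W\|_3\big).
\]
Define a map on this space by
\[
(\varphi,W)\mapsto\Big(\int_0^t\Theta\,dt',\ \int_\R\cG(t-t')\cH\,dt'\Big),
\]
where $\Theta$ and $\cH$ are evaluated at $(t',\varphi(t'),W(t'))$. By Proposition \ref{lin}, $\int\|\cG(t)\|e^{|t|/\cK}dt\le C\cK^2$. So the new $W$ is bounded by $C\cK^4\varrho^2\le\varrho$, and the map has Lipschitz constant at most $C\cK^4\varrho<1$.

Its fixed point belongs to $C^1(\R;\R^n\times\cX^1)$ and solves the system. The corresponding $V$ satisfies $\|V-R_\varphi Z\|_3\le\varrho+\delta\le\nu$.
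\end{proof}

\subsection{Proof of Theorem \ref{main}}
Let $U$ be the field with coefficients $z_k=e^{\im N\omega_kt}V_k$, where $V$ is given by Lemma \ref{persist}. It solves \eqref{bouss}--\eqref{force}, is bounded in $H^3$, and is smooth by parabolic regularity.

By \eqref{close}, up to an error $C\nu$ in $H^3$, the field $U(t)$ is a sum of at most $5n+1$ sines whose amplitudes are those of $Z$. The wavenumbers of level $j$ are $\asymp\rho^j$. By \eqref{sizes} and $h<1/3$, the amplitudes satisfy
\[
c_j\asymp\rho^{-hj},\qquad |w_j|\asymp\rho^{-(1-h)j/2}\le\rho^{-hj}.
\]
Since $\sum_j\rho^{-hj}\min(1,\rho^j\ell)\le C\ell^h$, we obtain (i). Next, \eqref{nsize} gives
\[
\nu\|\nabla U\|_{L^2}^2\asymp\nu\sum_{j\le n}\rho^{(2-2h)j}\asymp1 .
\]
Summing the squared amplitudes over $|k|\ge K$ gives (iii) for $K\le|C_n|$. The error is harmless because $\nu\ll\rho^{-hn}$. Item (iv) follows from $\|\nabla U\|_{L^\infty}\le C\cK$, after increasing $\mathfrak p$.

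It remains to separate the two dissipation rates in (ii). Let $k=C_n$. By \eqref{Veq}, $|\dot V_k|\le\nu^{-C}$, so an integration by parts gives $|\int_t^{t+1}z_k^2|\le\nu^{-C}/N$. Hence $\int_t^{t+1}u_k^2$ and $\int_t^{t+1}\theta_k^2$ both equal $\frac12\int_t^{t+1}|z_k|^2$, up to this error. Since $\nu|k|^2|z_k|^2\asymp1$, the claim follows for $\mathfrak p$ large. \qed

\section{Proof of Proposition \ref{lin}}\label{sec:lin}

\subsection{Reduction to the active shells}
The operator $\cL-\nu\Delta$ involves only the modes that interact with the support of $Z$. By Lemma \ref{terms}, these satisfy $|k|\le C\rho^n$. On higher modes $\cL=\nu\Delta$, and (ii) is the smoothing estimate for the heat equation.

On the finite-dimensional space of the remaining modes, we use the Euclidean norm in the variables $V_k/\sqrt{\omega_k}$ for vectors of the types $A,B,C$, and $V_k$ for the others. It is equivalent to $\|\cdot\|_{3/2}$ and $\|\cdot\|_3$ up to powers of $\nu$, and $\|\cL\|\le\nu^{-C}$ on this space. We let $\mathsf P_0$ be the orthogonal projection onto the span of the $\cJ_lZ$. These vectors are mutually orthogonal and have norm at least $\nu^C$, which gives the bound on $\pi$.

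It is enough to show that $\mathsf P_0\cL=\cL\mathsf P_0=0$ and that, after complexification,
\begin{equation}\label{resolv}
\|(\im\tau-\cL)^{-1}\|\le\nu^{-C}\quad\text{on }\ker\mathsf P_0,\qquad\tau\in\R .
\end{equation}
Indeed, a Neumann series extends this bound to a strip $|\operatorname{Re}\lambda|\le\nu^{C'}$. The Green function is given by Cauchy integrals of $e^{t\lambda}(\lambda-\cL)^{-1}$ over two rectangles, one on each side of the strip, and (ii) follows.

By Lemmas \ref{terms} and \ref{closed}, $\cL$ splits into the following blocks.

\smallskip
\emph{Modes outside $\cS$.} The modes with $k_1=0$ are purely damped, and they act as sources for the others. The others are coupled only through triads whose vector $A$ or $B$ is in the support of $Z$. By \eqref{3w}, such a coupling has the form $\dot Y_C=gY_B$, $\dot Y_B=-\bar gY_C$, or the same with $A$ in place of $B$. It is skew-symmetric. The block is therefore triangular with dissipative diagonal blocks, and \eqref{resolv} holds on it.

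\smallskip
\emph{The gates $-1$ and $n$.} Here $Z$ vanishes, and the modes are coupled in pairs through $c_0$ and $c_n$, respectively. After a phase rotation and separation of real and imaginary parts, each pair gives a real symmetric $2\times2$ matrix. The diagonal entries are $\asymp\nu$ and $\asymp\nu\rho^{2n}$ in modulus. The off-diagonal entries are $\asymp1$ and $\asymp(\rho\kappa)^n$. By \eqref{nsize} the latter dominate, so the eigenvalues are real and have modulus at least $c$.

\smallskip
\emph{The active shells.} All other modes of $\cS$ are purely damped, except for $c_0,\dots,c_n$ and the gates $0,\dots,n-1$. To describe this last block, let
\[
S(c,c')=\begin{pmatrix}0&M(c,c')\\M(c,c')^T&0\end{pmatrix},\qquad D=\operatorname{diag}(D_a,D_b),\qquad J=\operatorname{diag}(1,1,-1,-1),
\]
and define
\[
T_j=\rho^jS(c_j,c_{j+1})-\mu\rho^{2j+2}D,\qquad (Gx)_j=\rho^jS(x_j,x_{j+1})w_j\quad(x\in\R^{n+1}).
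\]
Let $T=\bigoplus T_j$ and $D_c=\operatorname{diag}(\mu\rho^{2j})$. Linearize \eqref{shell}. The real parts evolve by the matrix $\mathtt L_+$ below. For the imaginary parts, $S$ is replaced by $-S=JSJ$ in $T_j$. After conjugation by $J$, they evolve by $\mathtt L_-$:
\[
\mathtt L_\pm=\begin{pmatrix}-D_c&-G_\pm^T\\G_\pm&T\end{pmatrix},\qquad G_+=G,\qquad G_-=JG .
\]
In these coordinates $\cJ_jZ$ is the vector $w_j$ in the block $\mathtt L_-$. We have $T_jw_j=0$, because $Z$ is an equilibrium. We also have $G_-^Tw_j=0$, because $JS$ is antisymmetric. So $w_j$ is both a left and a right null vector of $\mathtt L_-$. This proves (i). It remains to prove \eqref{resolv} for $\mathtt L_+$, and for $\mathtt L_-$ on the orthogonal complement of the $w_j$.

\subsection{The coupling coefficients}
Introduce the nonlinear rates and the damping rates
\[
\lambda_j=(\rho\kappa)^j\zeta,\qquad\delta_j=\mu\rho^{2j+2}.
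\]
By \eqref{nsize}, $\sum_{j<n}\delta_j/\lambda_j=o(1)$. By Lemma \ref{asym},
\[
\lambda_j^{-1}T_j=\begin{pmatrix}0&M_*\\M_*&0\end{pmatrix}+O(\varepsilon),\qquad M_*=\begin{pmatrix}1&-1\\-1&1\end{pmatrix}.
\]
The matrix $D^{-1/2}T_jD^{-1/2}$ has eigenvalues $0$, $-2\delta_j$ and $\pm\rho^j\|\mathsf m(c_j,c_{j+1})\|-\delta_j$, by \eqref{E1}. Ostrowski's theorem \cite[Theorem 4.5.9]{HJ} says that a congruence by $D^{1/2}$ multiplies each ordered eigenvalue by a factor between the extreme eigenvalues of $D$. So $T_j$ has eigenvalues
\[
\beta_j^0=0,\qquad-\beta_j^1\approx\delta_j,\qquad\pm\beta_j^\pm\approx\lambda_j .
\]
The corresponding orthonormal eigenvectors can be chosen as
\[
u_j^0=\frac{w_j}{|w_j|}=\tfrac12(1,1,1,1)+O(\varepsilon),\quad u_j^\pm=\tfrac12(1,-1,\pm1,\mp1)+O(\varepsilon),\quad u_j^1=\tfrac12(1,1,-1,-1)+O(\varepsilon).
\]
The expression for $u_j^1$ follows from the other three by orthogonality.

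Write $x_j=d_jX_j$, with $d_j$ as in \eqref{dj}, and put $e_j(X)=X_j-X_{j+1}$. Then
\[
(Gx)_j=e_j(X)\,g_j+X_{j+1}\,\tilde g_j,\qquad g_j=\rho^jd_jS(1,0)w_j,\qquad\tilde g_j=\rho^jS(d_j,d_{j+1})w_j .
\]
By \eqref{sizes}, $|g_j|^2\approx E\lambda_j$ and $g_j/|g_j|=u_j^0+O(\varepsilon)$. By \eqref{tangent}, $u_j^0\cdot\tilde g_j=0$. Euler's identity for $\Phi$ and \eqref{tangent} give
\[
(d_j,d_{j+1})=\frac{d_{j+1}}{c_{j+1}}\Big(c_j-\frac{\Phi_j}{\partial_1\Phi_j},\,c_{j+1}\Big).
\]
Since $\rho^jS(c_j,c_{j+1})w_j=\delta_jDw_j$ and $\rho^j\Phi_j=\delta_j$, it follows that
\[
|\tilde g_j|\lesssim\delta_j|w_j|/\zeta\approx\sqrt{E\lambda_j}\,\delta_j/\lambda_j .
\]

For $a\in\{0,1,+,-\}$, denote by $g_j^a$ and $\tilde g_j^a$ the components along $u_j^a$ of $g_j,\tilde g_j$ in the case of $\mathtt L_+$, and of $Jg_j,J\tilde g_j$ in the case of $\mathtt L_-$. In the second case $g_j^0=0$, and the index $a=0$ is omitted. Let $a_*=0$ for $\mathtt L_+$ and $a_*=1$ for $\mathtt L_-$. We have shown that
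\begin{equation}\label{comp}
|g_j^{a_*}|^2\approx E\lambda_j,\qquad|g_j^a|^2\lesssim\varepsilon^2E\lambda_j\ \ (a\ne a_*),\qquad\tilde g_j^0=0,\qquad|\tilde g_j^a|\lesssim\sqrt{E\lambda_j}\,\frac{\delta_j}{\lambda_j}.
\end{equation}

\subsection{The resolvent estimate}
Let $(\im\tau-\mathtt L_\pm)(x,v)=(y_c,y_w)=:y$. We write $R$ for any quantity bounded by $\nu^{-C}|y|$, and we must show that $|x|+|v|\le R$. We may assume that $|\tau|\le2\|\mathtt L_\pm\|\le\nu^{-C}$. We may also assume that $\tau\ne0$, since the bound will be uniform in $\tau$.

For $\mathtt L_+$, define $\tilde X$ by $\tilde X_n=0$ and $g_j^0e_j(\tilde X)=-u_j^0\cdot y_{w,j}$. Then $|\tilde X|\le R$. Subtracting $\tilde X$ from $X$, we reduce to a right-hand side of size $R$ with no components along the $u_j^0$. For $\mathtt L_-$ this is already the case.

Now eliminate $v=(\im\tau-T)^{-1}(G_\pm x+y_w)$. Since $|\beta_j^a|\ge c\nu$ for $a\ne0$, we obtain, for every $Y\in\mathbb C^{n+1}$,
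\begin{equation}\label{weak}
\sum_{i=0}^n(\im\tau+\mu\rho^{2i})d_i^2X_iY_i+\sum_{j=0}^{n-1}\sum_a\frac{\big(g_j^ae_j(X)+\tilde g_j^aX_{j+1}\big)\big(g_j^ae_j(Y)+\tilde g_j^aY_{j+1}\big)}{\im\tau-\beta_j^a}=\sum_i\tilde y_iY_i,
\end{equation}
with $|\tilde y|\le R$. Let $H_j,H_j',H_j''$ be the sums over $a$ of $(g_j^a)^2$, $g_j^a\tilde g_j^a$ and $(\tilde g_j^a)^2$, each divided by $\im\tau-\beta_j^a$. In $H_j$ the term $a=a_*$ has the largest numerator and the smallest denominator, and it dominates for small $\varepsilon$. Thus \eqref{comp} gives
\begin{equation}\label{Hbounds}
|H_j|\gtrsim\frac{E\lambda_j}{|\tau|+\delta_j},\qquad|H_j|+|H_j'|+|H_j''|\lesssim\frac{E\lambda_j}{|\tau|},\qquad|H_j'|\lesssim E,\qquad|H_j''|\lesssim E\frac{\delta_j}{\lambda_j}.
\end{equation}

One may think of \eqref{weak} as a chain with masses $d_j^2\approx\kappa^{2j}$ and spring constants $E\lambda_j$. Let $\mathsf b$ be a large absolute constant. Define $j_0\in\{0,\dots,n\}$ by requiring that, for $0\le j<n$,
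\[
\tau^2\kappa^{2j}\ge\mathsf bE\lambda_j\quad\Longleftrightarrow\quad j<j_0 .
\]

\smallskip
\emph{Step 1: the heavy masses barely move.} For $j<j_0$, take for $Y$ the $j$-th coordinate vector. By \eqref{Hbounds}, with $X_{-1}=0$,
\[
|\tau|\kappa^{2j}|X_j|\lesssim\frac{E\lambda_j}{|\tau|}\big(|X_{j-1}|+|X_j|+|X_{j+1}|\big)+R .
\]
Here $|\tau|\kappa^{2j}\ge\nu^C$. We fix $\mathsf b$ so large that this implies $|X_j|\le\frac18(|X_{j-1}|+|X_{j+1}|)+R$. By induction on $j$ we get $|X_j|\le\frac14|X_{j+1}|+2R$. Therefore
\begin{equation}\label{step1}
|X_j|\le4^{j-j_0}|X_{j_0}|+R,\qquad j<j_0 .
\end{equation}

\smallskip
\emph{Step 2: the light masses move together.} Let $\Sigma=\sum_{j\ge j_0}|e_j(X)|$, so that $|X_i|\le|X_n|+\Sigma$ for $i\ge j_0$. For $j_0\le j<n$, take $Y_i=1$ for $i>j$ and $Y_i=0$ otherwise. Then \eqref{weak} reads
\[
H_je_j(X)=\sum_{i>j}(\im\tau+\mu\rho^{2i})d_i^2X_i-H_j'X_{j+1}+\sum_{i\ge j}\big(H_i'e_i(X)+H_i''X_{i+1}\big)-\sum_{i>j}\tilde y_i .
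\]
We have $\sum_{i>j}d_i^2\lesssim\kappa^{2j+2}$ and $\sum_i\mu\rho^{2i}d_i^2\lesssim E$. Together with \eqref{Hbounds}, this gives
\[
|e_j(X)|\lesssim\chi_j\,(|X_n|+\Sigma)+R,\qquad\chi_j=\frac{(|\tau|+\delta_j)(|\tau|\kappa^{2j+2}+E)}{E\lambda_j}.
\]
Since $\delta_j\kappa^{2j+2}\le E$,
\[
\chi_j\lesssim\kappa^2\frac{\tau^2\kappa^{2j}}{E\lambda_j}+\frac{|\tau|}{\lambda_j}+\frac{\delta_j}{\lambda_j}.
\]
The first two terms decrease geometrically in $j$. At $j=j_0$ the first is at most $\mathsf b\kappa^2$. The square of the second is at most
\[
\frac{\mathsf bE}{\kappa^{2j_0}\lambda_{j_0}}=\frac{\mathsf bE}{\zeta(\rho\kappa^3)^{j_0}}\lesssim\frac{\mathsf bE_*^2}{f}.
\]
Hence $\sum_{j\ge j_0}\chi_j\lesssim\mathsf b\varepsilon^2+E_*\sqrt{\mathsf b/f}+o(1)$. Choosing $\varepsilon$, then $E_*$, then $\nu$ small, we obtain $\Sigma\le|X_n|+R$. Combining this with \eqref{step1}, we conclude that
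\begin{equation}\label{obs}
\max_j|X_j|+\sum_j|e_j(X)|\lesssim|X_n|+R .
\end{equation}

\smallskip
\emph{Step 3: the energy identity.} Take $Y=\overline X$ in \eqref{weak}, and take real parts. The first sum is at least $\mu\rho^{2n}d_n^2|X_n|^2\approx E|X_n|^2$. The real part of $(\im\tau-\beta)^{-1}$ is $-\beta/(\tau^2+\beta^2)$. So in the second sum only the terms with $a=+$ can be negative. By \eqref{comp} and \eqref{obs}, their total size is at most
\[
\sum_j\frac{|g_j^+e_j(X)+\tilde g_j^+X_{j+1}|^2}{\beta_j^+}\lesssim E\sum_j\Big(\varepsilon^2|e_j(X)|^2+\frac{\delta_j^2}{\lambda_j^2}|X_{j+1}|^2\Big)\lesssim E\,(\varepsilon^2+o(1))\,(|X_n|+R)^2 .
\]
Thus
\[
|X_n|^2\lesssim(\varepsilon^2+o(1))(|X_n|+R)^2+R(|X_n|+R).
\]
The implicit constant is absolute. For small $\varepsilon$ and $\nu$ we get $|X_n|\le R$, and then $|x|\le R$ by \eqref{obs}.

It remains to bound $v$. Its components with $a\ne0$ are bounded by $R$, by the formula for $v$. For $\mathtt L_+$, we pair the equation $G^Tv=y_c-(\im\tau+D_c)x$ with the vector $(d_iY_i)$, where $Y$ is as in Step 2 and $0\le j<n$ is arbitrary. Since $\tilde g_i^0=0$ for all $i$, this gives $|g_j^0\,u_j^0\cdot v_j|\le R$. Hence $|v|\le R$. This proves \eqref{resolv} and Proposition \ref{lin}. \qed

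\section{Comparison with physical literature}\label{sec:phys}

The first two triads in \eqref{gate} lie in the PSI regime of \cite{DJOV}. For large $\rho$, the secondary waves have nearly half the primary frequency and are about $\rho$ times shorter. By \eqref{3w} and \eqref{Gamma0}, the square of the inviscid growth rate of such a pair is
\[
|V_C|^2\,\frac{(A\times B)^2(\ell_C-\ell_B)(\ell_A-\ell_C)(\ell_A+\ell_B+\ell_C)^2}{64\,|A|^2|B|^2|C|^2}.
\]
A travelling wave of buoyancy amplitude $\epsilon$ is one half of a standing wave with $|V_C|=2\epsilon/N$. With this value, the expression is the quantity $\epsilon^2\mathtt e(\boldsymbol\mu)$ of \cite[Theorem 2]{BMP}.

Repeated subharmonic decay alone would lower the frequency at each step. The last two triads in \eqref{gate} restore it, and this is what makes the cascade self-similar. Successions of triadic instabilities under monochromatic forcing have been observed experimentally \cite{Bro}, though we do not claim that those flows follow our network.

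The regime differs from that of wave kinetic theory \cite{SBS,Xi}, which assumes random phases and a continuum of resonances. There the flux at fixed amplitude decreases like $1/N$. Here the resonances are discrete, the phases within each triad are locked, and the flux is of order one uniformly in $N$. By Theorem \ref{main}(ii) and (iv), a fixed fraction of the injected energy goes into irreversible mixing while the Richardson number tends to infinity.

Finally, $(u_1,u_2,\theta)$ may be read as a three-dimensional velocity field independent of $x_3$. System \eqref{bouss} is then the Navier--Stokes system in a frame rotating about the $x_1$-axis \cite{Ver}. Theorem \ref{main} therefore also describes forced inertial waves.

\appendix
\section{Proof of Lemma \ref{arith}}\label{app}

Choose distinct primes $p_1,p_2>11$ that do not divide $\rho(\rho^2-1)$. Consider the rational numbers $s_b>2$, with denominator prime to $55p_1p_2$, such that
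\[
s_b\equiv5\ \ (\mathrm{mod}\ 25),\qquad s_b\equiv2\ \ (\mathrm{mod}\ 11),\qquad s_b\equiv1\ \ (\mathrm{mod}\ p_1),\qquad s_a\equiv1\ \ (\mathrm{mod}\ p_2).
\]
For a fixed large denominator, the admissible numerators fill an arithmetic progression of step $275p_1p_2$. Hence these numbers are dense in $(2,\infty)$.

\smallskip
\emph{Proof of (ii).} Modulo $p_1$ we have $s_a-1\equiv2/(\rho-1)$ and $s_a+1\equiv2\rho/(\rho-1)$. So $\rho$ and $\xi$ are $p_1$-adic units, while $\eta$ is not. In the same way, $\rho$ and $\eta$ are $p_2$-adic units, while $\xi$ is not. A relation $\rho^i\eta^j\xi^l=1$ therefore forces $j=l=0$, and then $i=0$.

\smallskip
\emph{Proof of (i).} Put $x_i=1+rs_i^2$. The product of the four numbers $x_1^{-1/2}\pm x_2^{-1/2}\pm x_3^{-1/2}$, multiplied by $(x_1x_2x_3)^2$, equals
\[
(x_1x_2+x_2x_3+x_3x_1)^2-4x_1x_2x_3(x_1+x_2+x_3).
\]
Let $\mathsf e_1,\mathsf e_2,\mathsf e_3$ be the elementary symmetric functions of $s_1^2,s_2^2,s_3^2$. As a polynomial in $r$, the expression above is
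\[
\cQ(r)=-3-4\mathsf e_1r-6\mathsf e_2r^2-12\mathsf e_3r^3+(\mathsf e_2^2-4\mathsf e_1\mathsf e_3)r^4 .
\]
Let $\cQ_*$ be this polynomial for the triple $(1,s_b,s_a)$. Its leading coefficient is
\[
(s_a^2-s_b^2)^2-2s_a^2s_b^2(s_a^2+s_b^2)+s_a^4s_b^4 .
\]
We claim that $\cQ_*$ is an irreducible quartic over $\Q$.

The numbers $s_a$ and $s_b$ have $5$-adic valuation $1$, and $s_a^2-s_b^2=4\rho s_b^2/(\rho-1)^2$ has valuation $2$. So the coefficients of $\cQ_*$, in increasing degree, have valuations $0,\,0,\,\ge2,\,4,\,4$. The Newton polygon has a side of length $3$ and slope $4/3$. Hence $\cQ_*$ has an irreducible cubic factor over $\Q_5$. If $\cQ_*$ were reducible over $\Q$, it would therefore have a rational root.

Modulo $11$ we have $(1,s_b^2,s_a^2)\equiv(1,4,3)$, and so
\[
-\cQ_*(r)\equiv r^4+r^3+4r^2-r+3 .
\]
The values of this polynomial at $r=0,1,\dots,10$ are $3,8,8,1,9,1,3,10,8,7,8$. It has no root modulo $11$, and its leading coefficient is a unit. So $\cQ_*$ has no rational root, and the claim follows.

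The number $r$ in \eqref{reso} is a root of $\cQ_*$, so it has degree $4$. Suppose that a rational triple $(s_1,s_2,s_3)$ satisfies the relation in (i). Its polynomial $\cQ$ vanishes at $r$ and has degree at most $4$, so it is a constant multiple of $\cQ_*$. Both polynomials have constant term $-3$, and so $\cQ=\cQ_*$. The two triples therefore have the same $\mathsf e_1,\mathsf e_2,\mathsf e_3$, which means that $\{s_1^2,s_2^2,s_3^2\}=\{1,s_b^2,s_a^2\}$. \qed

\end{document}
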